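\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym}
\usepackage{hyperref}
\usepackage{fullpage}

\newcounter{thm} \numberwithin{thm}{section}
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Claim}{Claim}
\DeclareMathOperator{\ord}{ord}


\begin{document}

\baselineskip=17pt

\title{The optimal growth rate for iterated sums and products over $\mathbb R$ and $\mathbb C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $C$ such that
\[
\max\{|kA|,|A^{(k)}|\}\geq |A|^{\frac{\log k}{\log\log k+C}}
\]
for every finite $A\subset\mathbb C$ and every $k\geq 2$. For large $k$, we construct arbitrarily large sets of reals for which the reverse inequality holds with $-C$ in place of $C$. The best exponent known before over $\mathbb R$ was $(\log k)^c$ for a small $c>0$. As an application, we find the sharp constant in the Erd\H{o}s-Szemer\'edi problem on subset sums and subset products. We also show that over $\mathbb R$ four variables are enough to pass the exponent $3/2$, and that sixteen give $\frac32+\frac1{61}$.
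\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A\subset\mathbb C$ and $k\in\mathbb N$, the $k$-fold sum set and product set of $A$ are
\[
kA:=\{a_1+\dots+a_k: a_i\in A\},\qquad A^{(k)}:=\{a_1\cdots a_k: a_i\in A\}.
\]
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that one of these two sets must have size at least $|A|^{k-o(1)}$. For $A\subset\mathbb Z$, Bourgain and Chang \cite{BC} proved that
\begin{equation}\label{growth}
\max\{|kA|,|A^{(k)}|\}\geq |A|^{h}
\end{equation}
with an exponent $h$ tending to infinity with $k$, and P\'alv\"olgyi and Zhelezov \cite{PZ} obtained $h=c\log k/\log\log k$ for some $c>0$.

Both proofs rely on prime factorisation, and the problem over $\mathbb R$ has developed more slowly. The incidence method of Elekes, Nathanson and Ruzsa \cite{ENR} gives every exponent below $3/2$. Roche-Newton \cite{RN} passed this threshold, with the bound
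\begin{equation}\label{RNbound}
\max\{|16A|,|A^{(16)}|\}\geq |A|^{\frac32+\frac1{162}-o(1)}.
\end{equation}
Unbounded growth then followed from work of Mudgal \cite{Mu}, combined with the weak polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. As recorded in \cite{BSSZ}, this gives \eqref{growth} over $\mathbb R$ with $h=(\log k)^c$. See \cite{HMS} for an extension to algebraic groups.

In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently disproved the conjecture over $\mathbb R$, showing that $h$ can be at most $O(\log k/\log\log k)$, even for large sets (see also \cite{So}). They suggested that this is the true order of magnitude. Our main result confirms this, with leading constant $1$.

\begin{Theorem}\label{thm:main}
There is an absolute constant $C>0$ such that, for every finite $A\subset\mathbb C$ and every integer $k\geq2$,
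\[
\max\{|kA|,|A^{(k)}|\}\geq |A|^{\frac{\log k}{\log\log k+C}}.
\]
\end{Theorem}

A refinement of the construction in \cite{BSSZ} shows that, for large $k$, only the value of $C$ can be improved.

\begin{Theorem}\label{thm:sharp}
There is an absolute constant $C>0$ such that, for every sufficiently large $k$, there are arbitrarily large finite sets $A\subset\mathbb R$ with
\[
\max\{|kA|,|A^{(k)}|\}\leq |A|^{\frac{\log k}{\log\log k-C}}.
\]
\end{Theorem}

Equivalently, the least $k$ for which \eqref{growth} holds for all real sets, or for all complex sets, is $(h\log h)^h2^{O(h)}$ as $h\to\infty$.

Theorem \ref{thm:main} comes from a general bound for the additive energies of a set in terms of its linear dimension and its multiplicative rank $r$ (Theorem \ref{thm:energy} below). The earlier approach over $\mathbb R$ uses the quantitative Subspace Theorem \cite{AV}, which loses a factor $n^{O(n^4r)}$ for an equation in $n$ variables. We avoid that theorem. Instead, we extend the prime-by-prime decomposition of Chang \cite{Ch} to $r$ well-chosen places of a number field, archimedean places included. To get the right constant we also need a version of the weak polynomial Freiman-Ruzsa theorem in which the rank is asymptotically sharp (Theorem \ref{thm:rank}).

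Our application concerns the sets $\Sigma(A)$ and $\Pi(A)$ of all sums and all products of subsets of $A$, with the empty subset allowed.

\begin{Theorem}\label{thm:subset}
There is an absolute constant $C>0$ such that, for every $A\subset\mathbb C$ with $|A|=N\geq2$,
\[
\max\{|\Sigma(A)|,|\Pi(A)|\}\geq N^{\frac{\log N}{\log\log N+C}}.
\]
\end{Theorem}

For sets of integers, Chang \cite{Ch} answered a question from \cite{ES} by proving such a bound with exponent $c\log N/\log\log N$, for a constant $c<1$. Earlier work over $\mathbb C$ is in \cite{Chi}. The leading constant $1$ is optimal already over $\mathbb Z$. Indeed, following \cite{ES,Ch}, let $p_1,\dots,p_J$ be the first $J$ primes and let $A=\{\prod p_i^{e_i}:0\leq e_i<J\}$. Then $N=J^J$, and both $|\Sigma(A)|\leq N(p_1\cdots p_J)^J$ and $|\Pi(A)|\leq (NJ)^J$ are at most $N^{(1+o(1))J}$.

Theorem \ref{thm:main} gives no information when $k$ is small. In that range we prove the following improvement of \eqref{RNbound}, whose exponents we do not expect to be optimal.

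\begin{Theorem}\label{thm:small}
For every finite $A\subset\mathbb R$,
\[
\max\{|4A|,|A^{(4)}|\}\gg|A|^{\frac32+\frac1{319}}\qquad\text{and}\qquad
\max\{|16A|,|A^{(16)}|\}\gg|A|^{\frac32+\frac1{61}}.
\]
\end{Theorem}

The proof is independent of the others. It combines a more economical form of the squeezing argument in \cite{RN} with a theorem of Cushman, Demeter and Wu \cite{CDW}. Kokkinos and Roche-Newton \cite{KRN} had already remarked that the latter theorem allows a slight gain in \eqref{RNbound}.

\subsection{Notation}
We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\leq CY$ for an absolute constant $C$, and subscripts indicate any further dependence. Logarithms and the Shannon entropy $H(\cdot)$ are taken to base $2$, $\ln$ is the natural logarithm, and $\log^+x=\max\{0,\log x\}$. A uniform random element of a finite set $S$ is denoted by $U_S$. The $n$-fold additive energy $E_n(A)$ is the number of solutions to $a_1+\dots+a_n=a_{n+1}+\dots+a_{2n}$ in $A$. The \emph{linear dimension} of a finite non-empty set $A\subset\mathbb C^\times$ is the dimension of its span over $\mathbb Q$. Its \emph{multiplicative rank} is the torsion-free rank of the group generated by $A/A$.

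\section{Preliminary results}

For finitely supported random variables $X,Y$ in an abelian group, the entropic Ruzsa distance is
\[
d[X;Y]:=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y)\geq0,
\]
where $X',Y'$ are independent copies of $X,Y$. The one deep input to Theorem \ref{thm:main} is the entropy form of Marton's conjecture \cite[Theorem 1.8]{GGMT}.

\begin{Theorem}\label{thm:PFR}
For any random variables $X,Y$ in $\mathbb F_2^m$, there is a subgroup $G\leq\mathbb F_2^m$ such that
\[
d[X;U_G]+d[Y;U_G]\leq 11\,d[X;Y].
\]
\end{Theorem}

We also need a known martingale inequality (see Rio \cite{Rio}). We include the short proof for complex values.

\begin{Lemma}\label{lem:mart}
Let $q\geq2$ be an even integer, and let $X,Y$ be bounded complex random variables with $\mathbb E[Y\mid X]=0$. Then
\[
\|X+Y\|_q^2\leq\|X\|_q^2+(q-1)\|Y\|_q^2.
\]
\end{Lemma}

\begin{proof}
Let $\epsilon>0$ and $\psi(s)=\epsilon+\mathbb E|X+sY|^q$ for real $s$. The hypothesis gives $\psi'(0)=0$. By H\"older's inequality,
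\[
\psi''(s)\leq q(q-1)\,\mathbb E|X+sY|^{q-2}|Y|^2\leq q(q-1)\psi(s)^{1-2/q}\|Y\|_q^2.
\]
Hence $(\psi^{2/q})''\leq\frac2q\psi^{2/q-1}\psi''\leq2(q-1)\|Y\|_q^2$. Apply Taylor's theorem on $[0,1]$ and let $\epsilon\to0$.
\end{proof}

Theorem \ref{thm:sharp} uses the following consequence of the Golod-Shafarevich Theorem; see \cite[Theorem 4]{HMR} or \cite[Proposition 2.3]{ABG}.

\begin{Theorem}\label{thm:tower}
There are a prime $p$ and a constant $C_0$ such that, for infinitely many $d$, there is a totally real number field of degree $d$ and discriminant at most $C_0^d$ in which $p$ splits completely.
\end{Theorem}

The remaining three results are needed only for Theorem \ref{thm:small}. The first is the higher convexity theorem of Hanson, Roche-Newton and Rudnev \cite{HRNR}, in the case of the $3$-convex function $\ln x$ (see also \cite[Theorem 2.1]{RN}).

\begin{Theorem}\label{thm:HRNR}
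For every finite non-empty $X\subset(0,\infty)$,
\[
|X^{(8)}/X^{(7)}|\gg\frac{|X|^{15}}{|X+X-X|^{11}(\log 2|X|)^{25}}.
\]
\end{Theorem}

The second follows from \cite[Theorem 1.1]{CDW}, applied to the curve $(t,e^t)$, and the Cauchy-Schwarz inequality.

\begin{Theorem}\label{thm:CDW}
For every finite $A\subset(0,\infty)$ and $\epsilon>0$, we have $|3A||A^{(3)}|\gg_\epsilon|A|^{3-\epsilon}$.
\end{Theorem}

The third is the Pl\"unnecke-Ruzsa inequality.

\begin{Theorem}\label{thm:Plun}
If $X,Y$ are finite non-empty sets in an abelian group and $|X+Y|\leq K|Y|$, then $|uX-vX|\leq K^{u+v}|Y|$ for all $u,v\in\mathbb N$.
\end{Theorem}

\section{The main general result}

This section contains the part of the proof of Theorem \ref{thm:main} in which addition and multiplication interact.

\begin{Theorem}\label{thm:energy}
Let $A\subset\mathbb C^\times$ be a finite non-empty set with linear dimension at most $D$ and multiplicative rank at most $r$. Then, for all $n\in\mathbb N$,
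\begin{equation}\label{energy}
E_n(A)^{1/n}\leq 2^{46D}(480n)^r|A|.
\end{equation}
In particular,
\begin{equation}\label{sums}
|nA|^{1/n}\geq\frac{|A|}{2^{46D}(480n)^r}.
\end{equation}
\end{Theorem}

\begin{proof}
Since $|nA|E_n(A)\geq|A|^{2n}$ by Cauchy-Schwarz, we only need to prove \eqref{energy}.

We first reduce to algebraic numbers. Consider the $\mathbb Q$-algebra generated by the numbers $a$, $a^{-1}$ and $(a-b)^{-1}$, where $a,b\in A$ and $a\neq b$. By the Nullstellensatz, it has a homomorphism to $\overline{\mathbb Q}$. This map is injective and non-zero on $A$. It does not increase the linear dimension or the multiplicative rank, and it does not decrease $E_n(A)$. So we may assume that $A$ lies in a number field $F$. Let $d=[F:\mathbb Q]$, and let $\mathbb E_\sigma$ denote the average over the $d$ embeddings $\sigma:F\to\mathbb C$. None of our bounds will depend on $d$.

By a \emph{level function} we mean a map $\ell:F^\times\to\mathbb Z$ of one of the forms
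\[
\ell(x)=-\ord_{\mathfrak p}(x)\qquad\text{or}\qquad \ell(x)=\lfloor\log|\sigma x|\rfloor,
\]
where $\mathfrak p$ is a non-zero prime ideal of $\mathcal O_F$ and $\sigma$ is an embedding. We call a unit $u\in\mathcal O_F^\times$ \emph{small} if
\[
\mathbb E_\sigma(\log|\sigma u|)^2\leq1.
\]
The first claim bounds the cost of splitting a set according to one level function. For rational primes, with a constant of order $n^2$, it is due to Chang \cite{Ch}. The archimedean case is a Littlewood-Paley inequality of the kind found in \cite{ST}. The linear dependence on $n$ is essential for us, and we prove both cases together.

\begin{Claim}\label{claim1}
Let $\ell$ be a level function, let $B\subset F^\times$ be finite, and put $B_j=\{x\in B:\ell(x)=j\}$. Then
\[
E_n(B)^{1/n}\leq40n\sum_jE_n(B_j)^{1/n}.
\]
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim1}]
Let $G$ be the additive group generated by $B$, taken as a discrete group, and give the dual torus $\widehat G$ its Haar probability measure. For $S\subset B$ and $\theta\in\widehat G$, put $f_S(\theta)=\sum_{x\in S}\theta(x)$. Writing $\|\cdot\|$ for the $L^{2n}$ norm, we have $\|f_S\|^2=E_n(S)^{1/n}$.

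For each $j\in\mathbb Z$ there is a positive definite function $\phi_j:G\to[0,1]$ with $\phi_j(0)=1$ such that, for $x\neq0$,
\begin{equation}\label{phi}
\phi_j(x)=0\ \text{ if }\ell(x)\geq j,\qquad \phi_j(x)\geq1-2^{\ell(x)-j+3}\ \text{ if }\ell(x)<j.
\end{equation}
For a prime ideal, take the indicator function of the subgroup $\{x:\ord_{\mathfrak p}(x)>-j\}$. For an embedding, take the product of Fej\'er multipliers
\[
\phi_j(x)=\max\{0,1-2^{1-j}|\operatorname{Re}\sigma x|\}\cdot\max\{0,1-2^{1-j}|\operatorname{Im}\sigma x|\}.
\]
By Bochner's theorem, there is a random character $\omega_j\in\widehat G$ with $\mathbb E\,\omega_j(x)=\phi_j(x)$ for all $x\in G$.

Fix a residue class modulo $5$, and let $j_1<\dots<j_m$ be the values of $\ell$ on $B$ in this class. Write $f_i=f_{B_{j_i}}$, and let $T_i$ be the operator which multiplies the coefficient of $\theta(x)$ by $\phi_{j_i}(x)$. Define
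\[
g_0=0,\qquad g_i=T_ig_{i-1}+f_i.
\]
Let $\theta$ be Haar distributed and independent of $\omega=\omega_{j_i}$, and put $X=g_{i-1}(\theta)$ and $Y=f_i(\theta\omega)$. The first part of \eqref{phi} gives $\mathbb E[Y\mid\theta]=0$. Also, $\theta\omega$ is Haar distributed and independent of $\omega$, and $\phi_{j_i}$ is real, so
\[
\mathbb E[X+Y\mid\theta\omega]=g_i(\theta\omega).
\]
Conditional expectation does not increase the norm, and so Lemma \ref{lem:mart} gives
\[
\|g_i\|^2\leq\|X+Y\|^2\leq\|g_{i-1}\|^2+2n\|f_i\|^2.
\]
Thus $\|g_m\|^2\leq2n\sum_i\|f_i\|^2$. For $x\in B_{j_i}$, the coefficient of $\theta(x)$ in $g_m$ is
\[
\prod_{l>i}\phi_{j_l}(x)\geq1-\sum_{l\geq1}2^{3-5l}\geq\frac12.
\]
For trigonometric polynomials with non-negative coefficients, the $L^{2n}$ norm is increasing in each coefficient. Therefore
\[
\Big\|\sum_if_i\Big\|^2\leq4\|g_m\|^2\leq8n\sum_i\|f_i\|^2.
\]
Summing over the five residue classes, using the triangle inequality and Cauchy-Schwarz, proves the claim.
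\end{proof}

We can afford only $r$ applications of Claim \ref{claim1}, whereas $d$ may be arbitrarily large. The next claim shows that $r$ suitable level functions control all the others on average.

\begin{Claim}\label{claim2}
There is a family of at most $r$ level functions with the following property. Every $S\subset A$ on which they are all constant can be split into at most $12^r$ parts, such that the ratio of any two elements in the same part is a small unit.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim2}]
Let $\Gamma$ be the group generated by $A/A$. The map $x\mapsto(\ord_{\mathfrak p}x)_{\mathfrak p}$ on $\Gamma$ has kernel $\Gamma_0=\Gamma\cap\mathcal O_F^\times$. If its image has rank $r_1$, then we can choose $r_1$ primes whose valuations vanish simultaneously only on $\Gamma_0$. We put the corresponding level functions into our family.

The vectors $L(u)=(\log|\sigma u|)_\sigma$ with $u\in\Gamma_0$ span a subspace of $\mathbb R^d$ of dimension $s\leq r-r_1$. If $s=0$ we are done. Otherwise, let $Q$ be a $d\times s$ matrix whose columns are a basis of this subspace. Choose rows $\sigma_1,\dots,\sigma_s$ for which the $s\times s$ minor has the largest absolute value, and add the level functions of these embeddings to the family. After a change of basis, these rows form the identity matrix. Thus, for $u\in\Gamma_0$,
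\[
L(u)=Qz(u),\qquad\text{where } z(u)=(\log|\sigma_iu|)_{i=1}^s.
\]
All $s\times s$ minors of $Q$ now have absolute value at most $1$. The same is true of the smaller minors, since any non-zero minor can be completed, using rows of the identity matrix, to an $s\times s$ minor with the same absolute value. Expanding in principal minors and using the Cauchy-Binet formula,
\begin{equation}\label{det}
\det\Big(I+\frac sdQ^TQ\Big)\leq\sum_{j=0}^s\Big(\frac sd\Big)^j\binom sj\binom dj\leq\sum_{j=0}^s\binom sj\frac{s^j}{j!}\leq(2e)^s.
\end{equation}

Define a norm on $\mathbb R^s$ by $\|z\|_*^2=|z|^2/s+|Qz|^2/d$, where $|\cdot|$ is Euclidean length. Its unit ball $\mathcal E$ lies in the Euclidean ball $\mathcal B$ of radius $\sqrt s$, and $\operatorname{vol}\mathcal E\geq(2e)^{-s/2}\operatorname{vol}\mathcal B$ by \eqref{det}. Let $Z$ be a maximal subset of $[-1,1]^s\subset\mathcal B$ whose points are more than $1/2$ apart in this norm. The sets $z+\frac14\mathcal E$ with $z\in Z$ are disjoint and lie in $\frac54\mathcal B$, so
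\[
|Z|\leq5^s(2e)^{s/2}\leq12^s.
\]

Now let $S$ be as in the statement, and fix $x_0\in S$. For every $x\in S$ we have $x/x_0\in\Gamma_0$ and $z(x/x_0)\in[-1,1]^s$. Assign $x$ to a point of $Z$ within distance $1/2$ of $z(x/x_0)$. If $x$ and $y$ are assigned to the same point, then $x/y$ is a unit and $|L(x/y)|^2/d\leq\|z(x/y)\|_*^2\leq1$, as required.
\end{proof}

It remains to count small units. For this we use the random sampling argument of Dudley \cite{Du}.

\begin{Claim}\label{claim3}
If $\mathcal U$ is a finite set of small units with linear dimension at most $D$, then $|\mathcal U|\leq2^{46D}$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim3}]
We may assume that $|\mathcal U|\geq2$. Let $u,v\in\mathcal U$ be distinct. The norm of $u-v$ is a non-zero integer, so $\mathbb E_\sigma\log|\sigma u-\sigma v|\geq0$. Hence
\[
\mathbb E_\sigma\log^+\frac1{|\sigma u-\sigma v|}\leq\mathbb E_\sigma\log^+|\sigma u-\sigma v|\leq1+\mathbb E_\sigma\log^+|\sigma u|+\mathbb E_\sigma\log^+|\sigma v|\leq3.
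\]
By Markov's inequality, a proportion at least $1-\frac14-\frac1{16}-\frac1{16}>\frac12$ of the embeddings satisfy
\begin{equation}\label{separated}
|\sigma u-\sigma v|\geq2^{-12},\qquad|\sigma u|\leq16,\qquad|\sigma v|\leq16.
\end{equation}

Let $V$ be the $\mathbb Q$-span of $\mathcal U$. Choose an embedding $\sigma$ and a number $\tau\in[-16,16]$ uniformly and independently, and let $\xi(x)$ be $\operatorname{Re}\sigma x-\tau$ or $\operatorname{Im}\sigma x-\tau$ with equal probability. Then $\xi$ extends to an affine function on the real vector space $V\otimes_{\mathbb Q}\mathbb R$, which has dimension at most $D$. By \eqref{separated}, the probability that $\xi(u)$ and $\xi(v)$ have opposite signs is at least
\[
\frac12\cdot\frac12\cdot\frac{2^{-13}}{32}=2^{-20}.
\]
Take $m=\lceil2^{21}\ln|\mathcal U|\rceil\leq2^{22}\ln|\mathcal U|$ independent copies of $\xi$. Almost surely none of them vanishes at a point of $\mathcal U$, and by the union bound they separate all pairs of points with positive probability. So there is an arrangement of at most $m$ hyperplanes for which the points of $\mathcal U$ lie in distinct regions. With $\eta=2^{-23}$, the standard bound for the number of regions gives
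\[
|\mathcal U|\leq\sum_{i=0}^D\binom mi\leq\eta^{-D}(1+\eta)^m\leq2^{23D}|\mathcal U|^{1/2},
\]
and the claim follows.
\end{proof}

We now put the claims together. Partition $A$ into cells $S$ according to the values of the level functions from Claim \ref{claim2}. Dividing a part of a cell by one of its elements gives a set of small units with linear dimension at most $D$. Hence $|S|\leq12^r2^{46D}$ by Claim \ref{claim3}. Applying Claim \ref{claim1} once for each level function, and then the trivial bound $E_n(S)\leq|S|^{2n}$, we obtain
\[
E_n(A)^{1/n}\leq(40n)^r\sum_SE_n(S)^{1/n}\leq(40n)^r\sum_S|S|^2\leq2^{46D}(480n)^r|A|.\qedhere
\]
\end{proof}

\section{Sets whose iterated sum sets grow slowly}

For a box in $\mathbb Z^\rho$, the size of the $k$-fold sum set grows like $k^\rho$. The next theorem is a converse which recovers the dimension $\rho$ up to a factor $1+o(1)$. Here $2^tA$ denotes the $2^t$-fold sum set.

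\begin{Theorem}\label{thm:rank}
Let $t$ be an integer larger than a suitable absolute constant. Let $A$ be a finite non-empty subset of a vector space over $\mathbb Q$, with $|2^tA|\leq2^{\rho t}$. Then there is a subspace $W$ with
\[
\dim W\leq(1+O(t^{-1/4}))\rho
\]
such that $A$ meets at most $2^{O(\rho t^{-1/4})}$ cosets of $W$.
\end{Theorem}

The main step is the following lemma. Reduction modulo $2$, the fibring inequality and the repeated use of Theorem \ref{thm:PFR} in quotients all come from Green, Manners and Tao \cite{GMT}. They bound the dimension by a multiple of $\log K$, whereas we compare it with the growth of $B$.

\begin{Lemma}\label{lem:rank}
Let $B$ be a finite non-empty subset of a vector space over $\mathbb Q$ with $|B+B|\leq K|B|$. Let $0<\delta<1$ and $t\in\mathbb N$. Then there is a subspace $W$ with
\[
\dim W\leq(1+\delta)\frac{\log|2^tB|}t
\]
such that $B$ meets at most $K^{23/\delta}$ cosets of $W$.
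\end{Lemma}

\begin{proof}
Put $\eta=\delta/22$, and choose non-empty sets $P\subset B$ and $Q\subset-B$ which minimise
\[
\tau(P,Q):=d[U_P;U_Q]-\eta\log(|P||Q|).
\]
Let $\Lambda$ be the group generated by $(P-P)\cup(Q-Q)$, and let $W$ be its span. We have
\[
-\eta\log(|P||B|)\leq\tau(P,Q)\leq\tau(B,-B)\leq\log K-2\eta\log|B|,
\]
so $|P|\geq K^{-22/\delta}|B|$. As $P$ lies in one coset of $W$, the number of cosets meeting $B$ is at most $|B+P|/|P|\leq K^{23/\delta}$.

To bound $\dim W$, translate $P$ and $Q$ so that both contain $0$. They then lie in $\Lambda$ and together generate it, and $\tau$ is unaffected. Let $X=U_P$ and $Y=U_Q$ be independent, and let $\pi$ be any homomorphism defined on $\Lambda$. By the chain rule,
\[
H(X-Y)\geq H(\pi X-\pi Y)+H(X-Y\mid\pi X,\pi Y).
\]
Let $P'\subset P$ and $Q'\subset Q$ be the fibres of $\pi$ containing $X$ and $Y$. Since $\mathbb E\log|P'|=H(X)-H(\pi X)$, and similarly for $Q'$, this inequality rearranges to
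\[
\tau(P,Q)\geq\mathbb E\,\tau(P',Q')+d[\pi X;\pi Y]-\eta\big(H(\pi X)+H(\pi Y)\big).
\]
The minimality of $\tau(P,Q)$ now gives
\begin{equation}\label{quotients}
d[\pi X;\pi Y]\leq\eta\big(H(\pi X)+H(\pi Y)\big).
\end{equation}

We define subgroups $\Lambda_0\subset\Lambda_1\subset\cdots$ of $\Lambda$, starting from $\Lambda_0=\{2x:x\in\Lambda\}$. Given $\Lambda_i$, let $\pi_i:\Lambda\to\Lambda/\Lambda_i$ be the quotient map and put $h_i=H(\pi_iX)+H(\pi_iY)$. By \eqref{quotients} and Theorem \ref{thm:PFR}, there is a subgroup $G_i=\Lambda_{i+1}/\Lambda_i$ with
\[
d[\pi_iX;U_{G_i}]+d[\pi_iY;U_{G_i}]\leq\delta h_i/2.
\]
We have $d[\pi_iX;U_{G_i}]=H(\pi_{i+1}X)+\frac12\log|G_i|-\frac12H(\pi_iX)$, and similarly for $Y$. Therefore
\begin{equation}\label{step}
h_{i+1}+\log|G_i|\leq\frac{1+\delta}2h_i.
\end{equation}
Since also $h_i\leq h_{i+1}+2\log|G_i|$, it follows that $h_{i+1}\leq\delta h_i$. The group $\Lambda/\Lambda_0$ is finite, so the $h_i$ take finitely many values, and hence $h_m=0$ for some $m$. Then $P,Q\subset\Lambda_m$, and so $\Lambda_m=\Lambda$. Summing \eqref{step} and using $(1+\delta)/2<1$,
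\[
\dim W=\log|\Lambda/\Lambda_0|=\sum_{i<m}\log|G_i|\leq\frac{1+\delta}2h_0\leq\frac{1+\delta}2\log\big(|\pi_0P||\pi_0Q|\big).
\]

Finally, let $R\subset P$ contain one representative of each class in $\pi_0P$. The sums $x_0+2x_1+\dots+2^{t-1}x_{t-1}$ with $x_i\in R$ are distinct, as one sees by reducing modulo $\Lambda_0$, cancelling $x_0$, dividing by $2$ and repeating. They lie in $(2^t-1)P$, so $|\pi_0P|^t\leq|2^tB|$. The same holds for $Q$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose that a finite non-empty set $S$ satisfies $|2^sS|\leq2^L$, that $1\leq u<s/2$ is an integer, and that $0<\delta<1$. By the pigeonhole principle, there is some $u\leq j<2u$ with $|2^{j+1}S|\leq2^{L/u}|2^jS|$. Lemma \ref{lem:rank}, applied to $B=2^jS$ with $s-j$ in place of $t$, gives a subspace $W$ such that
\begin{equation}\label{onestep}
\dim W\leq\frac{(1+\delta)L}{s-2u},\qquad\log|2^uS\bmod W|\leq\frac{23L}{\delta u}.
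\end{equation}

We use this twice. First take $S=A$, $s=t$, $L=\rho t$, $\delta=t^{-1/4}$ and $u=u_1:=\lceil t^{3/4}\rceil$. We obtain a subspace $W_1$ of dimension at most $(1+O(t^{-1/4}))\rho$ such that the image $\bar A$ of $A$ modulo $W_1$ satisfies $\log|2^{u_1}\bar A|\leq23\rho t^{1/2}$.

Next take $S=\bar A$, $s=u_1$, $L=23\rho t^{1/2}$, $\delta=1/2$ and $u=\lfloor u_1/4\rfloor$. This gives a subspace $W_2$ of the quotient for which both bounds in \eqref{onestep} are $O(\rho t^{-1/4})$. The preimage of $W_2$ is the required subspace.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We may assume that $|A|\geq2$. We may also assume that $k$ is large, since for bounded $k$ and large $C$ the claimed exponent is at most $1$. Put $t=\lfloor\log k\rfloor$, and define $\rho$ by
\[
\max\{|kA|,|A^{(k)}|\}=2^{\rho t}.
\]
Since $|kA|\geq k+1$, we have $\rho\geq1$.

The quotient of $\mathbb C^\times$ by the group of roots of unity is divisible and torsion-free, so it is a vector space over $\mathbb Q$. Apply Theorem \ref{thm:rank} to the image of $A\setminus\{0\}$ in this space, and also to $A$ as a subset of the additive group $\mathbb C$. By pigeonholing over pairs of cosets, we find $A'\subset A\setminus\{0\}$ with $|A'|\geq2^{-O(\rho)}|A|$ whose linear dimension $D$ and multiplicative rank $r$ satisfy
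\[
D=O(\rho),\qquad r\leq(1+O(t^{-1/4}))\rho.
\]
Here we used $\rho\geq1$ to absorb the removal of $0$, and the extra dimension in the span of a coset. As $t^{-1/4}\log t$ is bounded, we have $t^r\leq2^{O(\rho)}t^\rho$. Now \eqref{sums} with $n=t$ gives
\[
2^\rho\geq|kA|^{1/t}\geq|tA'|^{1/t}\geq\frac{|A|}{2^{O(\rho)}t^\rho}.
\]
That is, $\log|A|\leq\rho(\log t+C')$ for an absolute constant $C'>0$. Since $t\leq\log k<t+1$, it follows that
\[
\rho t\geq\frac t{\log t+C'}\log|A|\geq\frac{\log k}{\log\log k+2C'+1}\log|A|,
\]
which is the required bound.\qed

\section{Proof of Theorem \ref{thm:sharp}}

The example in \cite{BSSZ} is a box in the unit lattice of a field of degree $d$. We also use the primes above a completely split prime, as in the unit distance counterexample \cite{ABG}. The multiplicative rank is then about twice the linear dimension, which allows a box with sides of length comparable to $\log k$.

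Let $F$ be a field from Theorem \ref{thm:tower}, with degree $d\geq k$, discriminant $\Delta$ and embeddings $\sigma_1,\dots,\sigma_d:F\to\mathbb R$. Let $\mathfrak p_1,\dots,\mathfrak p_d$ be the primes above $p$. Distinct elements of $\mathcal O_F$ differ by at least $1$ in some embedding, so
\begin{equation}\label{box}
|\{x\in\mathcal O_F:|\sigma_ix|\leq R\text{ for all }i\}|\leq(2R+1)^d.
\end{equation}

Let $Y\leq k$ be a positive integer, to be chosen later. For each pair $e,s\in\{1,\dots,Y\}^d$, define an ideal $\mathfrak a$ and a number $\lambda>0$ by
\[
\mathfrak a=\prod_i\mathfrak p_i^{e_i},\qquad\prod_i(\lambda2^{s_i})=\Delta^{1/2}\operatorname{N}(\mathfrak a).
\]
Note that $|\log\lambda|=O(Y)$. By Minkowski's theorem, we can choose a non-zero $x\in\mathfrak a$ with $|\sigma_ix|\leq\lambda2^{s_i}$ for all $i$. Write
\[
(x)=\mathfrak a\mathfrak b,\qquad u_i=s_i+\Big\lfloor\log\frac\lambda{|\sigma_ix|}\Big\rfloor.
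\]
The integral ideal $\mathfrak b$ has norm at most $\Delta^{1/2}$, and there are at most $\Delta\zeta_F(2)\leq2^d\Delta$ such ideals. The $u_i$ are non-negative integers with sum at most $\frac12\log\Delta=O(d)$, so there are $2^{O(d)}$ possibilities for $u=(u_1,\dots,u_d)$. There are at most $dY\leq d^2$ possibilities for $\sum s_i$.

It follows that at least $2^{-O(d)}Y^{2d}$ pairs $(e,s)$ share the same $\mathfrak b$, $u$ and $\sum s_i$. Let $A$ be the set of the corresponding numbers $x$. Given the shared data, $x$ determines $e$, then $\lambda$, and then $s$. Therefore
\begin{equation}\label{size}
|A|\geq2^{-O(d)}Y^{2d}.
\end{equation}

Every $x\in A$ satisfies $|\sigma_ix|\leq2^{C_1Y}$ for an absolute constant $C_1\geq1$. Choose $Y=\lfloor(\log k)/C_1\rfloor$. Then \eqref{box} gives $|kA|\leq(3k^2)^d$.

For $x\in A$ we have $\log|\sigma_ix|=-u_i+O(Y)$, where $u_i$ is fixed. Hence, as $z$ ranges over $A^{(k)}$, the vector $(\lfloor\log|\sigma_iz|\rfloor)_i$ takes at most $2^{O(d)}(kY)^d$ values. The ideal $(z)$ takes at most $(kY)^d$ values. If two elements have the same vector and the same ideal, then their ratio is a unit whose conjugates all lie in $[-2,2]$. By \eqref{box} there are at most $5^d$ such units. Thus $|A^{(k)}|\leq2^{O(d)}(kY)^{2d}$.

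Combining these bounds with \eqref{size}, we find that for large $k$,
\[
\frac{\log\max\{|kA|,|A^{(k)}|\}}{\log|A|}\leq\frac{\log k+\log\log k+O(1)}{\log\log k-O(1)}\leq\frac{\log k}{\log\log k-C}.
\]
The set $\sigma_1(A)\subset\mathbb R$ has the required property, and its size tends to infinity with $d$.\qed

\section{Applying Theorem \ref{thm:main} to subset sums and products}

Theorem \ref{thm:main} places no restriction on $k$ in terms of $|A|$, and here we use it with $k$ almost as large as $|A|$.

\begin{proof}[Proof of Theorem \ref{thm:subset}]
Let $M=\max\{|\Sigma(A)|,|\Pi(A)|\}$. Since $M\geq N$, we may assume that $N$ is large. We may also assume that $\log M\leq(\log N)^2$. Put $\epsilon=8(\log N)^2/N$.

Start with $S=\{0\}$ and $P=\{1\}$. As long as there is an unused non-zero $a\in A$ with
\[
|(S+a)\setminus S|>\epsilon|S|\qquad\text{or}\qquad|aP\setminus P|>\epsilon|P|,
\]
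replace $S$ by $S\cup(S+a)$ and $P$ by $P\cup aP$, and mark $a$ as used. We always have $S\subset\Sigma(A)$ and $P\subset\Pi(A)\setminus\{0\}$. Each step multiplies $|S||P|$ by at least $1+\epsilon\geq2^\epsilon$, so the process stops after at most $2(\log M)/\epsilon\leq N/4$ steps. The set $B$ of unused non-zero elements then has size at least $N/2$.

Let $k=\lfloor1/(2\epsilon)\rfloor$. The function $x\mapsto|(S+x)\setminus S|$ is subadditive, so $|S\cap(S+x)|\geq|S|/2$ for all $x\in kB$. Since $\sum_x|S\cap(S+x)|=|S|^2$, we get $|kB|\leq2|S|$. In the same way, $|B^{(k)}|\leq2|P|$. Theorem \ref{thm:main} now gives
\[
\log(2M)\geq\frac{\log k\,\log(N/2)}{\log\log k+O(1)}.
\]
As $k\leq N$ and $\log k=\log N-O(\log\log N)$, the result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}

By passing to the elements of one sign, and replacing $A$ by $-A$ if necessary, we may assume that $A=\{a_1<\dots<a_N\}\subset(0,\infty)$, with $N$ large. We first prove the following variant of the main inequality of \cite{RN}:
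\begin{equation}\label{squeeze}
|4A-3A|^{11}\,|A^{(2)}/A|^{15}\,|A^{(8)}/A^{(7)}|\gg\frac{N^{41}}{(\log N)^{25}}.
\end{equation}

For $1\leq i<N$, put $d_i=a_{i+1}-a_i$ and $q_i=a_{i+1}/a_i$. Let $d$ and $q$ be the $\lceil(N-1)/4\rceil$-th largest terms of these two sequences, counted with multiplicity. Each of the conditions $d_i\geq d$ and $q_i\geq q$ holds for at least a quarter of the indices, and at least half of the indices satisfy both $d_i\leq d$ and $q_i\leq q$. Define
\[
R=(A/A)\cap(1,q],\qquad E=(3A-3A)\cap(-d,2d].
\]
The sets $a_iR$ with $q_i\geq q$ are disjoint subsets of $A^{(2)}/A$. The sets $a_i+E$ with $d_i\geq d$ lie in $4A-3A$, and cover each point at most three times. Hence
\[
|R|\ll|A^{(2)}/A|/N,\qquad|E|\ll|4A-3A|/N.
\]
By the pigeonhole principle, there is $\lambda\in R$ for which $X=\{a_i:d_i\leq d,\ q_i=\lambda\}$ has size $\gg N^2/|A^{(2)}/A|$. For $a_i\in X$ we have $(\lambda-1)a_i=d_i\in(0,d]$. So the dilate of $X+X-X$ by $\lambda-1$ lies in $E$, and $|X+X-X|\leq|E|$. Applying Theorem \ref{thm:HRNR} to $X$ gives \eqref{squeeze}.

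Now let $k\in\{4,16\}$, and write
\[
|jA|=N^{x_j},\qquad|A^{(j)}|=N^{y_j},\qquad\alpha=\max\{x_k,y_k\}.
\]
Suppose that $|uA-vA|=N^T$ and $m=u+v$. Theorem \ref{thm:Plun} with $Y=jA$ gives $T\leq x_j+m(x_{j+1}-x_j)$, or equivalently $T-x_{j+1}\leq(1-\frac1m)(T-x_j)$. Iterating this for $3\leq j<k$ and using $x_k\leq\alpha$, we get
\[
T\leq\alpha+w_m(\alpha-x_3),\qquad\text{where }w_m=\left(\Big(\frac m{m-1}\Big)^{k-3}-1\right)^{-1}.
\]
The same holds for products, with $y_3$ in place of $x_3$. Substituting into \eqref{squeeze},
\[
41-o(1)\leq27\alpha+11w_7(\alpha-x_3)+(15w_3+w_{15})(\alpha-y_3).
\]
Both $\alpha-x_3$ and $\alpha-y_3$ are non-negative, and by Theorem \ref{thm:CDW} their sum is at most $2\alpha-3+o(1)$. With $w=\max\{11w_7,15w_3+w_{15}\}$, it follows that
\[
\alpha\geq\frac32+\frac1{54+4w}-o(1).
\]
For $k=4$ we have $w=\max\{66,44\}$, so $54+4w=318$. For $k=16$ we have $11w_7<1.72$ and $15w_3+w_{15}<0.77$, so $54+4w<61$. This proves both bounds.\qed

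\begin{thebibliography}{99}

\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, arXiv:2605.20695.

\bibitem{AV} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009).

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. 17 (2004).

\bibitem{Ch} M.-C. Chang, \emph{The Erd\H{o}s-Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003).

\bibitem{Chi} K. Chipeniuk, \emph{Sums and products of distinct sets and distinct elements in $\mathbb C$}, arXiv:0902.3506.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

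\bibitem{Du} R. M. Dudley, \emph{Central limit theorems for empirical measures}, Ann. Probab. 6 (1978).

\bibitem{ENR} G. Elekes, M. B. Nathanson and I. Z. Ruzsa, \emph{Convexity and sumsets}, J. Number Theory 83 (2000).

\bibitem{ES} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, in Studies in Pure Mathematics, Birkh\"auser, Basel, 1983.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).

\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms 66 (2025).

\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Cutting towers of number fields}, Ann. Math. Qu\'e. 45 (2021).

\bibitem{HRNR} B. Hanson, O. Roche-Newton and M. Rudnev, \emph{Higher convexity and iterated sum sets}, Combinatorica 42 (2022).

\bibitem{HMS} J. Harrison, A. Mudgal and H. Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

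\bibitem{KRN} M. Kokkinos and O. Roche-Newton, \emph{Growth beyond exponent $3/2$ for convexity and iterated sum sets}, arXiv:2609.15265.

\bibitem{Mu} A. Mudgal, \emph{An Elekes-R\'onyai theorem for sets with few products}, Int. Math. Res. Not. IMRN (2024).

\bibitem{PZ} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman-Ruzsa conjecture}, Adv. Math. 392 (2021).

\bibitem{Rio} E. Rio, \emph{Moment inequalities for sums of dependent random variables under projective conditions}, J. Theoret. Probab. 22 (2009).

\bibitem{RN} O. Roche-Newton, \emph{A better than $3/2$ exponent for iterated sums and products over $\mathbb R$}, arXiv:2304.00853.

\bibitem{ST} A. Seeger and W. Trebels, \emph{Low regularity classes and entropy numbers}, Arch. Math. 92 (2009).

\bibitem{So} J. Solymosi, \emph{One arithmetic gadget, two problems}, arXiv:2609.17453.

\end{thebibliography}

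\end{document}
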